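\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Env}{\mathcal{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\REV}{\mathrm{REV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\seeproof}[1]{\noindent\emph{Proof.} See Appendix~\ref{#1}.\hfill$\square$\par\medskip}

\begin{document}
\title{The Limits of Pay-as-Bid Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how much welfare an auction can guarantee when winners pay their own bids and the designer does not know the distribution of values. With independent values, the guarantee can be arbitrarily close to the first best under every downward-closed feasibility constraint. With correlated values, identical units, and many bidders, the best guarantee is $1-1/e$, so the first-price and discriminatory auctions cannot be improved upon. If at least three bidders have independent positive values, one bid per bidder and a monotone allocation rule suffice for nearly optimal welfare or, under regularity, nearly optimal revenue. With two bidders they do not suffice for welfare.
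\end{abstract}

\section{Introduction}

In many markets, a bid is an offer that the auctioneer may accept or reject but may not reprice. Procurement tenders, treasury sales, and advertising exchanges commonly work in this way. Bidders then shade their bids, and because they shade by different amounts, the highest bids need not come from the highest values. In this paper, we ask how much of the resulting loss is forced by the payment format and how much can be removed by a better rule for choosing winners.

We study bidders with private values for being served and a constraint on who can be served together. The designer chooses the messages and the allocation rule, without knowing the prior. The only restriction is that a winner pays a price named in her own message and a loser pays nothing. We evaluate an auction by the fraction of first-best welfare that it attains in its worst equilibrium under the worst prior.

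This fraction is known for the usual rule, under which the highest bid wins. For one item, it is $1-1/e^2$ with independent values \citep{JL} and $1-1/e$ with correlated values \citep{ST,Syr}. When bidders are complements, it can vanish as the market grows. To our knowledge, the best fraction across \emph{all} allocation rules was not known, even for one item.

Our first result is that, with independent values, the format forces no loss. For every downward-closed constraint and every $\eps>0$, a single auction attains a $1-\eps$ fraction of the first best in every equilibrium under every prior (Theorem~\ref{thm:ind}). The auction requires each bidder to offer her expected critical value conditional on winning. The designer cannot compute this price, but the bidder's rivals can, and a small chance of being served induces them to supply the necessary information.

Our second result is that, with correlated values, the format forces the entire loss of the usual rule. With $m$ units and $n$ bidders, no auction guarantees more than $1-1/e+O((m/n)^{1/4})$ (Theorem~\ref{thm:cor}). The bound allows randomization, unequal treatment of bidders, and arbitrary messages, and it holds even if bidders play the best equilibrium. Thus, in large markets the first-price auction and its multi-unit version are optimal pay-as-bid auctions.

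In Section~\ref{sec:single}, we return to independent values and impose the most familiar interface: each bidder submits one number, and raising it never lowers her chance of winning. With three or more bidders whose values are positive, this costs nothing. A monotone rule can make the digits of an optimal bid reveal the bidder's value and beliefs. We obtain nearly optimal welfare and, under regularity, nearly optimal revenue, without any samples from the prior (Theorem~\ref{thm:single}). The welfare result fails with two bidders, and it fails with correlated values even if the designer knows the prior.

Our positive results rely on a common prior and exact best responses, and the single-bid auction also needs bids of unlimited precision. They settle what the format permits in Bayes--Nash equilibrium and are not proposals for practice. Our impossibility results apply even to auctions of this kind.

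\medskip
\noindent\emph{Related literature.} Our paper is closest to work on the price of anarchy of auctions, surveyed by \citet{Har}. The bound $1-1/e$ is due to \citet{ST}; see also \citet{HHT}. We use their randomized deviation for the easy half of Theorem~\ref{thm:cor}. \citet{Syr} shows that the bound is tight for the first-price auction, using a strong bidder whose rivals share a random value. Our hard prior builds on his example and adds the states needed to defeat every allocation rule. \citet{DK} bound what the smoothness method can prove for any pay-as-bid auction. Theorems~\ref{thm:ind} and~\ref{thm:single} show that such barriers do not extend to exact equilibrium with independent values.

A second strand designs non-truthful mechanisms from data. \citet{HT} observe that asymmetries appear to force a loss on designs that ignore the distributions, and they avoid it using samples of bids. \citet{HJNZ} use published forecasts of the allocation rule. Like these papers, we convert a truthful mechanism by dividing the interim payment of \citet{Mye} by the interim allocation. \citet{IS} use the same ratio as a posted price from which the allocation rule recovers the private information it needs. We also read information off prices, but our rule does not know the prior and must work in every equilibrium.

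Finally, a designer can learn the prior from the bidders \citep{CR,ACM,Bro}. We borrow from this work the scoring of one bidder's forecast in order to set another's price, and from \citet{AM} the use of small-probability lotteries to pin down reports in successive rounds. \citet{FH} set such cross-reporting aside as fragile and focus on the pay-as-bid and all-pay formats. Hiding a message in the low-order digits of a bid is a folklore device. What we add is that the message can be elicited exactly, without side payments, by a rule that is monotone in the bid. The pay-as-bid format therefore does not by itself exclude cross-reporting.

\section{Model}\label{sec:model}

There are $n\ge2$ bidders. An \emph{environment} is a family $\Env$ of sets of bidders who can be served together. It is closed under taking subsets and contains every singleton. In the \emph{$m$-unit environment}, where $1\le m\le n$, it consists of the sets of size at most $m$. Combinatorial auctions in which each bidder wants one known bundle are another example.

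Bidder $i$ has a value $v_i\ge0$ for being served and is risk neutral. A \emph{prior} is a distribution of $(v_1,\dots,v_n)$ with finite means. It is \emph{positive} if all values are positive almost surely.

\begin{definition}[Pay-as-Bid Auction]
A \emph{pay-as-bid auction} gives each bidder a standard Borel space of messages, one of which is to stay out. Each message carries a nonnegative price. The auction maps each message profile to a lottery over $\Env$ and never serves a bidder who stays out. A bidder who is served pays the price of her own message, and the others pay nothing. All maps are Borel measurable.
\end{definition}

We write $x_i$ for the probability that bidder $i$ is served at a message profile.

\paragraph{Timing.} The designer commits to an auction, knowing only the environment. Values are then drawn from a prior that the bidders know. Each bidder observes her own value, and all send messages simultaneously. An \emph{equilibrium} is a mixed Bayes--Nash equilibrium in which bidders with value zero stay out. Staying out is always optimal for such bidders, and we think of them as absent from the market.

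\paragraph{Objective.} Equilibrium welfare is $W=\E[\sum_iv_ix_i]$, and first-best welfare is $\OPT=\E[\max_{S\in\Env}\sum_{i\in S}v_i]$.

\begin{definition}[Guarantee]
An auction \emph{guarantees} $\rho$ on a class of priors if, for every prior in the class, an equilibrium exists and every equilibrium satisfies $W\ge\rho\cdot\OPT$.
\end{definition}

Whenever we choose a set in $\Env$ of maximal total weight, we break ties by a fixed order on $\Env$. A chosen bidder then remains chosen when her weight rises. We write $e_i(z)\in\{0,1\}$ for the indicator that $i$ is chosen at weights $z$.

\section{Analysis}\label{sec:analysis}

\subsection{Independent Values}

Suppose that a bidder who claims value $z$ is served with probability $X(z)>0$, where $X$ is strictly increasing. If she pays
\begin{equation}\label{eq:beta}
\beta(z)=z-\frac{\int_0^zX(t)\,dt}{X(z)}
\end{equation}
upon winning, then her unique best claim is her value. The price $\beta(z)$ is her expected critical value conditional on winning. With independent values, all of her types face the same function $X$, and her rivals know it.

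\begin{theorem}[Independent Values]\label{thm:ind}
For every environment and every $\eps\in(0,1)$, there is a pay-as-bid auction that guarantees $1-\eps$ on independent priors.
\end{theorem}
\seeproof{app:ind}

In the auction, each bidder submits a price, a claimed value, and a forecast of the distribution of claims. The auction selects the efficient set for the claims. It serves a selected bidder only if her price is at least \eqref{eq:beta}, computed from a rival's forecast. A bidder's own forecast affects her only through a small additional chance of being served, which rewards accuracy. Forecasts are therefore correct in every equilibrium, and correct forecasts make truthful claims strictly optimal.

\subsection{Correlated Values}

With correlated values, different types of a bidder face different competition, and the right price for one type may be a bargain for another. No allocation rule can remove this difficulty.

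\begin{theorem}[Correlated Values]\label{thm:cor}
Consider the $m$-unit environment.
\begin{enumerate}
\item Let $k\ge2$ be an integer and $n\ge7000\,mk^4$. For every pay-as-bid auction, there is a prior with finite support and $\OPT>0$ under which every equilibrium satisfies
\[
W\le\left(1-\frac1e+\frac3k\right)\OPT.
\]
\item For every $n$ and every $\rho<1-1/e$, some pay-as-bid auction guarantees $\rho$ on priors with finite support.
\end{enumerate}
Hence the supremum of the guarantees on these priors converges to $1-1/e$ as $n/m\to\infty$.
\end{theorem}
\seeproof{app:cor}

Part 2 is the known bound for the discriminatory auction, which serves the $m$ highest bids. We perturb that auction only to ensure that an equilibrium exists. The content of the theorem is Part 1.

To see the intuition, take one item. In most states, there is one strong bidder with value $V$. She is sometimes alone, and otherwise all her rivals share a lower value $w$. There are also rare states in which every bidder has value $w$.

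The rare states prevent the auction from favoring the strong bidder. If she could beat rivals of value $w$ at a price below $w$, then each bidder of value $w$ could copy her message and profit in the rare states. But the $n$ bidders together cannot earn more than the item is worth. Thus, when $n$ is large, beating rivals of value $w$ costs almost $w$, just as in the first-price auction.

The states in which she is alone prevent the auction from making her pay that much. Nobody else is present to report on the prior, and $V$ can be taken so large that any price the auction demands of a lone bidder is negligible. A high price would be wasted in these states. For a suitable distribution of $w$, she prefers to bid low and concede all the other states.

\section{Single Bids}\label{sec:single}

The auction of Theorem~\ref{thm:ind} uses rich messages. We now ask whether the price alone can carry them. A pay-as-bid auction is a \emph{monotone single-bid auction} if each message is a price $b_i\in[0,\infty)$, the price zero means staying out, and $x_i(b_i,b_{-i})$ is nondecreasing in $b_i$ for every $b_{-i}$.

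\subsection{Implementation}

Fix $\eps\in(0,1)$. A \emph{target} assigns to each positive independent prior $F$ and each $z\in(0,\infty)^n$ a lottery over $\Env$ that puts probability at least $\eps$ on the empty set. We require the lottery to be Borel in $(F,z)$ and its service probabilities $a^F_i(z)$ to satisfy
\begin{equation}\label{eq:smooth}
0\le a^F_i(z_i',z_{-i})-a^F_i(z_i,z_{-i})\le\frac1\eps\ln\frac{z_i'}{z_i}
\qquad\text{whenever }z_i'\ge z_i.
\end{equation}
Let $Q^F_i(v)=\E_{v_{-i}\sim F_{-i}}[a^F_i(v,v_{-i})]$. A target may depend on the prior, but the auction that implements it may not.

\begin{lemma}[Implementation with Single Bids]\label{lem:impl}
Let $n\ge3$. For every environment and every target, there is a monotone single-bid auction with the following properties under every positive independent prior $F$. An equilibrium exists. In every equilibrium, each bidder $i$ has a best response at every value $v>0$, and each such best response is served with probability between $Q^F_i(v)$ and $Q^F_i(v)+\eps/n$.
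\end{lemma}
\seeproof{app:impl}

A bid consists of a coarse level followed by a sequence of binary digits. Switching on a digit slightly raises both the price and the chance of being served, so the rule is monotone. The extra chance depends on the rivals' bids. Each digit of an optimal bid therefore answers a question of the form ``is this bet worth this price?'' Together, the answers reveal the bidder's value and her beliefs. Her main chance of being served depends on her own level and on what her rivals' digits reveal.

Call an independent prior \emph{regular} if each $F_i$ has a positive density $f_i$ on an interval and the virtual value $\varphi_i(v)=v-(1-F_i(v))/f_i(v)$ is nondecreasing there. By \citet{Mye}, the highest revenue of any Bayesian incentive compatible and interim individually rational mechanism is then $\REV=\E[\max_{S\in\Env}\sum_{i\in S}\varphi_i(v_i)]$.

\begin{theorem}[Single Bids]\label{thm:single}
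Let $n\ge3$. For every environment and every $\eps\in(0,1)$:
\begin{enumerate}
\item Some monotone single-bid auction guarantees $1-2\eps$ on positive independent priors.
\item Some monotone single-bid auction has an equilibrium under every regular prior and earns at least $(1-3\eps)\REV$ in every equilibrium.
\end{enumerate}
\end{theorem}
\seeproof{app:single}

The bidders may be asymmetric, and the auctions use no bound on the scale of values.

\subsection{The Role of the Assumptions}

The third bidder lets the auction settle a contest between two bidders using information that neither of them controls. She cannot be dispensed with.

\begin{proposition}[Two Bidders]\label{prop:two}
Consider one item and two bidders. There is $\rho<1$ such that no monotone single-bid auction guarantees $\rho$ on positive independent priors.
\end{proposition}
\seeproof{app:two}

Thus, with two bidders, monotone single-bid auctions are strictly weaker than those of Theorem~\ref{thm:ind}. The proposition also shows why Theorem~\ref{thm:single} assumes positive values: otherwise all but two bidders could be absent.

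Theorem~\ref{thm:cor} uses both absent bidders and the designer's ignorance of the prior. Correlation alone is enough to rule out near efficiency.

\begin{proposition}[Known Correlated Prior]\label{prop:known}
Consider one item and any $n\ge2$. There are $\rho<1$ and a positive prior with finite support under which every equilibrium of every pay-as-bid auction satisfies $W\le\rho\cdot\OPT$.
\end{proposition}
\seeproof{app:known}

\section{Conclusion}

We studied the best guarantee available to a designer who must charge winners their bids. With independent values, the inefficiency of the first-price auction is due to its allocation rule and can be designed away. With correlated values and many bidders, its worst-case inefficiency is due to the payment format.

Two questions remain. First, with correlated values we have not determined the best guarantee in small markets or when bidders are complements. Second, it would be useful to know whether the first-price auction is optimal for independent values when bidders only approximately best respond. Theorem~\ref{thm:single} suggests that a foundation for that auction should rest on such limits on bidders rather than on the form of bids.

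\appendix
\section{Proofs}

\subsection{Proof of Theorem~\ref{thm:ind}}\label{app:ind}

\noindent\textbf{Step 1 (The auction).} Let $\delta=\eps/(2n)$, and let $t_1,t_2,\dots$ enumerate the nonnegative rationals. A participant $i$ submits a price $b_i\ge0$, a claim $z_i>0$, and a forecast $G^i=(G^i_1,\dots,G^i_n)$ of distribution functions on $[0,\infty)$. A bidder who stays out is assigned the claim $0$. The \emph{referee} $r$ of bidder $i$ is the lowest-indexed other participant, if there is one. Bidder $i$'s score is
\[
\sigma_i=1-\frac1n\sum_{h\ge1}2^{-h}\Big[\sum_{j\ne i}\big(G^i_j(t_h)-\one\{z_j\le t_h\}\big)^2+\big(G^i_i(t_h)-G^r_i(t_h)\big)^2\Big]\in[0,1],
\]
where the last square is omitted if there is no referee.

For a profile $G$ of distributions, suppose that claims are drawn independently from $G$ and that all forecasts equal $G$. Let $S_i(G)\ge3/4$ be $i$'s expected score in this case, and define
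\begin{align*}
A_i(G)&=\delta S_i(G)+(1-\eps)\Pr[z_{-i}=0],\\
X_i(z;G)&=A_i(G)+\E\Big[\Big((1-\eps)e_i(z,z_{-i})+\frac{\delta z}{1+z}\Big)\one\{z_{-i}\ne0\}\Big].
\end{align*}
Let $\beta_i(z;G)\in[0,z)$ be given by \eqref{eq:beta} with $X=X_i(\cdot\,;G)$. A participant with no referee is served with probability $\delta\sigma_i+1-\eps$. A participant with referee $r$ is served with probability
\[
\delta\sigma_i+\Big((1-\eps)e_i(z)+\frac{\delta z_i}{1+z_i}\Big)\one\{b_i\ge\beta_i(z_i;G^r)\}.
\]
These probabilities are feasible. The terms with the factor $1-\eps$ are delivered by serving a lone participant or a subset of the efficient set. The other terms sum to at most $2n\delta=\eps$ and are delivered by serving singletons.

\medskip
\noindent\textbf{Step 2 (Forecasts).} Take any equilibrium. Claims are independent across bidders; let $G$ be the profile of their distributions. A bidder with $v_i>0$ earns a positive payoff from the price zero and the forecast $G$. Hence she participates and has $b_i<v_i$. If at most one bidder has a positive value with positive probability, then $W\ge(1-\eps)\OPT$ follows at once. Assume otherwise, so that every bidder has a referee with positive probability.

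Because $b_i<v_i$, and $i$'s forecast enters $x_i$ only through $\sigma_i$, her forecast maximizes her expected score. The score is additive over the components of the forecast. For $j\ne i$, the unique optimum is $G^i_j=G_j$. In particular, every referee of $i$ forecasts $G_i$ for her, so the unique optimum of the remaining component is $G^i_i=G_i$. Thus all forecasts equal $G$ almost surely.

\medskip
\noindent\textbf{Step 3 (Claims).} Write $X=X_i(\cdot\,;G)$, which is strictly increasing and exceeds $A_i(G)$. Consider value $v>0$, forecast $G$, claim $z$, and price $b$. If $b<\beta_i(z;G)$, the payoff is at most $vA_i(G)<\int_0^vX(t)\,dt$. Otherwise, it is
\[
(v-b)X(z)\le(v-z)X(z)+\int_0^zX(t)\,dt\le\int_0^vX(t)\,dt,
\]
with equality throughout if and only if $z=v$ and $b=\beta_i(v;G)$. Hence all claims are truthful and all prices are high enough, which gives $W\ge(1-\eps)\OPT$.

\medskip
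\noindent\textbf{Step 4 (Existence).} Let $F$ be the prior, and let each type $v>0$ of bidder $i$ submit $(\beta_i(v;F),v,F)$. A deviation with $b\ge v$ earns at most zero. A deviation with $b<v$ is weakly improved by using the forecast $F$, after which the weak inequalities of Step 3 apply. They require only that $X$ be nondecreasing, so this is an equilibrium under every independent prior. \hfill$\square$

\subsection{Proof of Theorem~\ref{thm:cor}}\label{app:cor}

Steps 1--4 prove Part 1. Fix an auction, and set $u=1/e$ and $\delta=u/(8k)$.

\medskip
\noindent\textbf{Step 1 (The prior).} Let $\alpha_i$ be the supremum, over $i$'s messages, of the probability that she is served when all others stay out. If $\alpha_i=0$, a prior under which only $i$ has a positive value proves the claim. So assume that every $\alpha_i$ is positive. For each $i$, fix a message $s_i^0$ that attains at least $(1-\frac1{4k})\alpha_i$. Choose $V>0$ so that the prices of all these messages are at most $V/(4k)$.

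For $j=1,\dots,k$, define
\[
\mu_j=u\big(e^{j/k}-e^{(j-1)/k}\big),\qquad
\theta_j=V\big(1-e^{-(j+1)/k}\big),\qquad
w_j=V\big(1-e^{-(j+2)/k}\big).
\]
Then
\begin{equation}\label{eq:facts}
u+\mu_1+\dots+\mu_j=ue^{j/k},\qquad \sum_{j=1}^k\mu_j=1-u,\qquad w_j-\theta_j\ge\frac V{e^2k}.
\end{equation}
The prior is proportional to the following weights.
\begin{itemize}
\item \emph{Lone states.} For each $i$, bidder $i$ has value $V$ and the others have value $0$. The weight is $\frac mn\cdot\frac u{\alpha_i}$.
\item \emph{Contested states.} For each $j$ and each set of $m$ bidders, these bidders have value $V$ and the others have value $w_j$. The weight is $\mu_j/\binom nm$.
\item \emph{Rare states.} For each $j$ and each set of $m-1$ bidders, these bidders have value $V$ and the others have value $w_j$. The weight is $\delta\mu_j/\binom n{m-1}$.
\end{itemize}
We compute payoffs and welfare as weighted sums over states. Normalization affects neither best responses nor $W/\OPT$. Because $\alpha_i\le1$, we have $\OPT\ge mV$.

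Fix an equilibrium. Suppose that a uniformly random set of $m-1$ of $i$'s rivals have value $V$, the rest have value $w_j$, and all follow their equilibrium strategies. Let $X_{ij}(s)$ be the probability that $i$ is then served if she sends $s$. This situation arises for type $V$ of bidder $i$ in contested states of total weight $\frac mn\mu_j$. It also arises for her type $w_j$ in rare states of total weight $\delta\mu_j\frac{n-m+1}n\ge\delta\mu_j/2$.

\medskip
\noindent\textbf{Step 2 (Low prices seldom win).} Let $\Pi_{ij}\ge0$ be the equilibrium payoff of type $w_j$ of bidder $i$. At most $m$ bidders are served in any state, and prices are nonnegative. Hence
\[
\sum_{i,j}\Pi_{ij}\le mV(1+\delta)(1-u)\le mV.
\]
Type $w_j$ may deviate to any message $s$ with price at most $\theta_j$. This yields a nonnegative payoff in every state, so the rare states and \eqref{eq:facts} give $\Pi_{ij}\ge\frac{\delta\mu_j}2\cdot\frac V{e^2k}X_{ij}(s)$. Define $L_i=\frac{16e^3k^2}V\sum_j\Pi_{ij}$. It follows that, for every message $s$ of bidder $i$ with price $b$,
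\begin{equation}\label{eq:leak}
\sum_{j:\,\theta_j\ge b}\mu_jX_{ij}(s)\le L_i,
\qquad\text{and}\qquad
\frac1n\sum_iL_i\le\frac{16e^3k^2m}n.
\end{equation}

\medskip
\noindent\textbf{Step 3 (Strong bidders choose low prices).} Consider type $V$ of a bidder $i$ with $L_i\le\delta$, and divide her payoffs by $m/n$. The message $s_i^0$ earns at least
\[
uV\Big(1-\frac1{4k}\Big)^2\ge uV\Big(1-\frac1{2k}\Big).
\]
A price of $V$ or more earns at most zero. Take a message with price $b\in(\theta_1,V)$, and let $j\le k$ be the largest index with $\theta_j<b$. After division by $m/n$, the weight with which she is served is at most $u$ in the lone state, at most $\mu_1+\dots+\mu_j+L_i$ in contested states, and at most $\delta$ in rare states. Also, $V-b<Ve^{-(j+1)/k}$. By \eqref{eq:facts}, her payoff is strictly less than
\[
V\big(ue^{-1/k}+2\delta\big)\le uV\Big(1-\frac3{4k}+\frac1{4k}\Big)=uV\Big(1-\frac1{2k}\Big),
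\]
where we used $e^{-1/k}\le1-\frac1k+\frac1{2k^2}\le1-\frac3{4k}$. Hence her equilibrium price is at most $\theta_1$ almost surely.

Let $Y_i$ be the expectation of $\sum_j\mu_jX_{ij}(s)$ over the equilibrium message of type $V$. If $L_i\le\delta$, then \eqref{eq:leak} gives $Y_i\le L_i$. Otherwise, $Y_i\le1<L_i/\delta$. In both cases $Y_i\le8ekL_i$, so
\[
\frac1n\sum_iY_i\le\frac{128e^4k^3m}n\le\frac1k,
\]
because $128e^4<7000$.

\medskip
\noindent\textbf{Step 4 (Welfare).} Lone states contribute at most $muV$ to welfare, and rare states at most $m\delta V$. In contested states, bidders with value $V$ contribute $\frac mnV\sum_iY_i\le mV/k$, and the others contribute at most $m\sum_j\mu_jw_j$. Moreover,
\[
\frac1V\sum_j\mu_jw_j=1-u-uk\big(1-e^{-1/k}\big)e^{-2/k}
\le1-u-u\Big(1-\frac1{2k}\Big)\Big(1-\frac2k\Big)\le1-2u+\frac1k.
\]
Adding these bounds gives $W\le mV(1-u+3/k)$, which proves Part 1.

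\medskip
\noindent\textbf{Step 5 (Part 2).} Fix $\eps\in(0,1)$ and $\lambda>1$. Participants bid integer powers of $\lambda$. With probability $1-\eps$, the auction serves the $m$ highest bids, or all participants if there are fewer. With probability $\eps$, it picks a bidder uniformly at random and, if she bid $b$, serves her with probability $g(b)=\sqrt b/(1+\sqrt b)$.

For a type $v>\lambda b$, raising the bid from $b$ to $\lambda b$ gains at least
\[
(v-\lambda b)\frac\eps n\big(g(\lambda b)-g(b)\big)-(\lambda-1)b,
\]
whatever the others do. This is positive for all small $b$. Bids above $v$ earn at most zero. Under a prior with finite support, we may therefore restrict the positive types to a large finite range of bids, and a Nash equilibrium of the resulting finite game is an equilibrium of the auction.

In any equilibrium, let $P$ be the $m$-th highest bid, or $0$ if there are fewer than $m$ bids. As in \citet{ST}, a type $v>0$ can draw $y$ with density $1/(v/\lambda-y)$ on $[0,(1-u)v/\lambda]$ and submit the smallest permitted bid that is at least $y$. This bid is at most $\lambda y$ and is among the $m$ highest if $y>P$. State by state, the deviation earns at least $(1-\eps)\big((1-u)v/\lambda-P\big)^+$. Summing over bidders and keeping in each state the $m$ highest values shows that total equilibrium payoffs are at least $(1-\eps)\big((1-u)\OPT/\lambda-m\E[P]\big)$. Revenue is at least $(1-\eps)m\E[P]$. Hence $W\ge(1-\eps)(1-u)\OPT/\lambda$. Take $\eps$ close to $0$ and $\lambda$ close to $1$. \hfill$\square$

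\subsection{Proof of Lemma~\ref{lem:impl}}\label{app:impl}

Set $c=\eps/(3n)$ and $\kappa=(c\eps/4)^2$. The \emph{levels} are $\ell_k=(1+\kappa)^k$ for $k\in\mathbb Z$.

\medskip
\noindent\textbf{Step 1 (A schedule for each prior).} Fix $F$ and $i$, and suppress them from the notation. Let $X(v)=c+Q(v)\le1$ and $U(v)=\int_0^vX(t)\,dt$. For $\ell>0$, define
\[
q(\ell)=\inf_{v>\ell}\frac{U(v)}{v-\ell}-c.
\]
The function $q$ is nondecreasing, $0\le q(\ell)\le Q(\infty)$, and
\begin{equation}\label{eq:env}
(v'-\ell)(c+q(\ell))\le U(v')\qquad\text{for all }v'>0.
\end{equation}
With $\beta$ as in \eqref{eq:beta}, convexity gives $U(v')\ge X(v)(v'-\beta(v))$. Hence
\begin{equation}\label{eq:reach}
c+q(\ell)\ge X(v)\qquad\text{whenever }\ell\ge\beta(v).
\end{equation}

We next define an ex post allocation $A(y,z_{-i})$ whose mean is $y$. Let $A(0,\cdot)=0$. If $0<y\le Q(0+)$, let $A(y,\cdot)=\frac y{Q(0+)}a_i(0+,\cdot)$. If $Q(0+)<y<Q(\infty)$, let $A(y,\cdot)=a_i(z,\cdot)$, where $z$ is the smallest solution of $Q(z)=y$; it exists because $Q$ is continuous by \eqref{eq:smooth}. These cases cover every $y=(q(\ell)-c)^+$. The function $A$ is nondecreasing in $y$, and
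\begin{equation}\label{eq:A}
\E[A(y,v_{-i})]=y,\qquad A(y,z_{-i})\le a_i(v,z_{-i})\ \text{ whenever }y\le Q(v).
\end{equation}
Call a level $\ell$ \emph{safe} for value $v$ if $q(\ell)-c\le Q(v)$.

\medskip
\noindent\textbf{Step 2 (Bids and digits).} Let $(r_h,t_h)_{h\ge1}$ be a sequence in which every pair of an integer $r\ge0$ and a rational $t>0$ occurs infinitely often. Let
\[
g_k=c+\kappa\frac{\sqrt{\ell_k}}{1+\sqrt{\ell_k}}.
\]
For each $k$, choose positive numbers $\eta_{k,h}$ such that
\[
3\eta_{k,1}<g_{k+1}-g_k,\quad 2t_1\eta_{k,1}<\ell_{k+1}-\ell_k,\quad
\eta_{k,h+1}\le\frac{\eta_{k,h}}4,\quad t_{h+1}\eta_{k,h+1}\le\frac{t_h\eta_{k,h}}4.
\]
Let $B$ be the set of bids
\[
b=\ell_k+\sum_hd_ht_h\eta_{k,h},\qquad k\in\mathbb Z,\quad d\in\{0,1\}^{\mathbb N}.
\]
These bids are ordered lexicographically by $(k,d)$, and $B$ is closed in $(0,\infty)$. For the purpose of allocation, any other positive bid is rounded down to the nearest element of $B$.

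Step 4 defines \emph{tests} $\tau_{i,r}(k,b_{-i})\in[0,1]$ for $r\ge0$, with $\tau_{i,0}=0$ and $\tau_{i,1}$ nondecreasing in $k$. The auction serves bidder $i$ with probability
\begin{equation}\label{eq:x}
x_i=\tau_{i,1}(k,b_{-i})+g_k+\sum_hd_h\eta_{k,h}\big(1+\tau_{i,r_h}(k,b_{-i})\big).
\end{equation}
Digit $h$ adds at least $\eta_{k,h}$, while all later digits together add at most $\frac23\eta_{k,h}$. The last two terms of \eqref{eq:x} sum to a number in $[g_k,g_{k+1})\subset[c,c+\kappa]$. Hence $x_i$ is strictly increasing in $b_i\in B$, and the auction is monotone. Small bids earn a positive payoff, so every best response of a type $v>0$ lies in $B$ and is below $v$.

\medskip
\noindent\textbf{Step 3 (Reading an optimal bid).} Take any numbers $\mu_{r,k}\in[0,1]$ with $\mu_{0,k}=0$ and $\mu_{1,k}$ nondecreasing in $k$. Let $\bar x(b)$ be \eqref{eq:x} with each test replaced by $\mu_{r,k}$. Consider the problem of maximizing $(v-b)\bar x(b)$ over $B$.

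A maximizer exists. Within a level, the objective is continuous in $d$ on a compact space. Levels $\ell_k\ge v$ yield at most zero. As $k\to-\infty$, the maximum within level $k$ tends to $v(c+\underline\mu)$, where $\underline\mu=\inf_k\mu_{1,k}$. But the bid $\ell_k$ yields at least $(v-\ell_k)(g_k+\underline\mu)$, which exceeds this limit for small $\ell_k$ because $g_k-c$ is of order $\sqrt{\ell_k}$. Thus only finitely many levels matter. Since $\bar x$ is strictly increasing, any selection of maximizers is nondecreasing in $v$ and hence Borel.

Let $b$ be a maximizer, with level $k$ and digits $d$. Write $\mu_r=\mu_{r,k}$ and $\Delta_h=t_h\eta_{k,h}$. Switching digit $h$ is unprofitable, so
\begin{align*}
d_h=0&\ \Longrightarrow\ (v-b-\Delta_h)(1+\mu_{r_h})\le t_h\,\bar x(b),\\
d_h=1&\ \Longrightarrow\ (v-b+\Delta_h)(1+\mu_{r_h})\ge t_h\,\bar x(b).
\end{align*}
For any bid in $B$, let $D_r$ be the infimum of the rationals $t>0$ such that $d_h=0$ for all but finitely many $h$ with $(r_h,t_h)=(r,t)$. Because $\Delta_h\to0$, a maximizer satisfies $D_r=(v-b)(1+\mu_r)/\bar x(b)$. Define
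\[
\hat\mu_r=\frac{D_r}{D_0}-1,\qquad
\hat v=b+D_0\Big(\hat\mu_1+g_k+\sum_hd_h\eta_{k,h}(1+\hat\mu_{r_h})\Big).
\]
Call a bid \emph{readable} if it is positive, $0<D_0<\infty$, and every $\hat\mu_r$ lies in $[0,1]$. For other bids, set $\hat v$ and all $\hat\mu_r$ to zero. These readings are Borel functions of the bid alone and do not depend on what the tests are. We have shown that
\begin{equation}\label{eq:read}
\text{every maximizer is readable and has }\hat v=v\text{ and }\hat\mu_r=\mu_r\text{ for all }r.
\end{equation}

\medskip
\noindent\textbf{Step 4 (The tests).} The tests of bidder $i$ with $r\ge3$ enumerate the following functions of $b_{-i}$, where $s$ ranges over the positive rationals.
\begin{itemize}
\item For each $j\ne i$, the indicator $\one\{\hat v_j\le s\}$. Denote the corresponding reading of $b_i$ by $\hat F^i_j(s)$.
\item The number $\hat F^{i+1}_i(s)$ just defined, with indices modulo $n$. Denote the corresponding reading of $b_i$ by $\hat F^i_i(s)$.
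\end{itemize}
Call $b_i$ \emph{clean} if three conditions hold: it is readable; the numbers $\hat F^i_j(s)$ are the values of the marginal distribution functions of a positive independent prior $\hat F^i$; and its level is safe for $\hat v_i$ under $\hat F^i$. Let $\tau_{i,2}$ be the indicator that all other bids are clean. Say that $b_i$ \emph{vouches} if its reading $\hat\mu_2$ equals $1$.

Bidder $i$'s \emph{gate is open} if all other bids are clean, vouch, and name the same prior $\hat F$. If the gate is closed, $\tau_{i,1}=0$. If it is open,
\begin{equation}\label{eq:main}
\tau_{i,1}(k,b_{-i})=\min\{q(\ell_k),c\}+A\big((q(\ell_k)-c)^+,\hat v_{-i}\big),
\end{equation}
where $q$ and $A$ are those of bidder $i$ under $\hat F$. This is nondecreasing in $k$ and at most $c+1-\eps\le1$.

We verify that \eqref{eq:x} is feasible at every bid profile. Apart from the term $A$, each $x_i$ is at most $2c+\kappa\le\eps/n$. These parts can be delivered by serving singletons with total probability at most $\eps$. It remains to deliver the terms $A$ with probability at most $1-\eps$. This is immediate if at most one gate is open. If two gates are open, then all bids are clean, and because $n\ge3$, they all name the same prior $\hat F$. By safety and \eqref{eq:A}, bidder $i$'s term is at most $a^{\hat F}_i(\hat v)$. Draw a set from the target lottery at $(\hat F,\hat v)$ and remove each member with the appropriate probability. The remaining set is feasible because $\Env$ is closed under subsets.

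\medskip
\noindent\textbf{Step 5 (Optimal levels).} Fix $F$ and $i$, and let $\ell$ be the level of a maximizer in Step 3 for value $v$. We consider two cases.

\emph{Case 1: $\mu_{1,k}=0$ for all $k$.} Small bids yield nearly $cv$, so $cv\le(v-\ell)(c+\kappa)$. By \eqref{eq:env} and $U(v)\le vX(v)$,
\[
c+q(\ell)\le X(v)\frac v{v-\ell}\le X(v)+\frac\kappa c\le X(v)+c.
\]
Thus $\ell$ is safe for $v$.

\emph{Case 2: $\mu_{1,k}=q(\ell_k)$ for all $k$.} Some level $\ell'$ lies in $[\beta(v),\beta(v)+\kappa v]$. If $\ell'\le v$, then by \eqref{eq:reach} it yields at least $(v-\ell')X(v)\ge U(v)-\kappa v$. If $\ell'>v$, then $U(v)-\kappa v\le0$. In either case, the maximum is at least $U(v)-\kappa v$. It is also at most $(v-\ell)(c+\kappa+q(\ell))$. Hence $(v-\ell)(c+q(\ell))\ge U(v)-2\kappa v$, and subtracting this from \eqref{eq:env} gives
\[
(v'-v)(c+q(\ell))\le U(v')-U(v)+2\kappa v\qquad\text{for all }v'>0.
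\]
Take $v'=(1\pm t)v$ with $t=\sqrt\kappa\le1/2$. Because $X$ is nondecreasing,
\[
Q((1-t)v)-2t\le q(\ell)\le Q((1+t)v)+2t.
\]
By \eqref{eq:smooth} and $|\ln(1\pm t)|\le2t$, we obtain
\begin{equation}\label{eq:close}
|q(\ell)-Q(v)|\le\frac{2t}\eps+2t\le c.
\end{equation}
Again $\ell$ is safe for $v$.

\medskip
\noindent\textbf{Step 6 (Every equilibrium).} Take an equilibrium under a positive independent prior $F$. By independence, all types of a bidder face the problem of Step 3 with the same test means. By \eqref{eq:read}, $\hat v_j=v_j$ almost surely for every $j$. Applying \eqref{eq:read} twice more gives first $\hat F^i_j=F_j$ for $j\ne i$ and then $\hat F^i_i=F_i$. Thus every bid is almost surely readable and names $F$.

Suppose that the bid of some bidder $j$ fails to be clean with positive probability. By \eqref{eq:read}, almost surely no other bidder vouches. Because $n\ge3$, every bidder has a rival other than $j$, so every gate is closed almost surely. Case 1 then shows that $j$'s level is safe almost surely. Her bid is therefore clean almost surely, a contradiction.

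Hence all bids are clean, all vouch, and all gates are open, almost surely. By \eqref{eq:A} and \eqref{eq:main}, we are in Case 2. Every type $v>0$ has a best response, and by \eqref{eq:x} and \eqref{eq:close}, each best response is served with probability between $Q(v)$ and $Q(v)+2c+\kappa\le Q(v)+\eps/n$.

\medskip
\noindent\textbf{Step 7 (Existence).} For each bidder $i$, consider the problem of Step 3 with $\mu_{1,k}=q(\ell_k)$, with $\mu_{2,k}=1$, and with mean $F_j(s)$ for the test whose reading is $\hat F^i_j(s)$. Let each type submit a maximizer. By \eqref{eq:read} and Case 2, every such bid reveals the true value, names $F$, is clean, and vouches. The actual test means are therefore the assumed ones at every level, so these strategies form an equilibrium. \hfill$\square$

\subsection{Proof of Theorem~\ref{thm:single}}\label{app:single}

Let $\xi_1,\dots,\xi_n$ be independent of each other and of the values, with $\ln\xi_i$ uniform on $[-\eps,0]$. Take any Borel rule that selects a feasible set from $(F,z)$ and is monotone in each bidder's own coordinate. With probability $1-\eps$, apply it to $(\xi_1z_1,\dots,\xi_nz_n)$, and otherwise serve nobody. This defines a target. Indeed, raising $z_i$ to $z_i'$ changes the distribution of $\ln(\xi_iz_i)$ by at most $\eps^{-1}\ln(z_i'/z_i)$ in total variation, which gives \eqref{eq:smooth}. Write $\tilde v_i=\xi_iv_i$.

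\medskip
\noindent\textbf{Step 1 (Welfare).} Use the efficient rule. By Lemma~\ref{lem:impl}, every equilibrium satisfies
\[
W\ge(1-\eps)\E\Big[\sum_iv_ie_i(\tilde v)\Big]
\ge(1-\eps)\E\Big[\max_{S\in\Env}\sum_{i\in S}\tilde v_i\Big]
\ge(1-\eps)e^{-\eps}\OPT\ge(1-2\eps)\OPT.
\]

\noindent\textbf{Step 2 (A target for revenue).} Let $R_i(p)=pF_i^{-1}(1-p)$ be the revenue curve, with $R_i(0)=0$ and with $F_i^{-1}(0)$ equal to the bottom $\underline v_i$ of the support. Let $\psi_i$ be the right derivative of its least concave majorant, with $\psi_i(1)=-\infty$. Let $\tilde F_i$ be the distribution function of $\tilde v_i$, which is continuous. Use the rule that selects a feasible set of maximal weight, where the weight of $i$ at $z$ is $\psi_i(1-\tilde F_i(z_i))$. This rule is monotone and Borel in $(F,z)$.

Now let $F$ be regular. For an interim allocation $Y$, write
\[
\mathcal R_i(Y)=\E\Big[v_iY(v_i)-\int_0^{v_i}Y(t)\,dt\Big]=\E[\varphi_i(v_i)Y(v_i)]-\int_0^{\underline v_i}Y(t)\,dt.
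\]
The quantiles $p_i=1-\tilde F_i(\tilde v_i)$ are independent and uniform, and $\psi_i(p)=\varphi_i(F_i^{-1}(1-p))$ almost everywhere. Given $p_{-i}$, bidder $i$ is selected when $p_i$ is below a threshold $p_i^*$. Hence
\[
\REV=\sum_i\E\Big[\int_0^{p_i^*}\psi_i(p)\,dp\Big]=\sum_i\E[R_i(p_i^*)].
\]
Because $e^{-\eps}v_i\le\tilde v_i\le v_i$, the corresponding threshold for $\tilde v_i$ is at least $e^{-\eps}F_i^{-1}(1-p_i^*)$, and given $\xi_i$, the threshold for $v_i$ is no lower. The functional $\mathcal R_i$ is linear, and on a threshold rule it equals the threshold times the probability of service. Therefore
\begin{equation}\label{eq:rev}
\sum_i\mathcal R_i(Q^F_i)\ge(1-\eps)e^{-\eps}\sum_i\E[R_i(p_i^*)]\ge(1-2\eps)\REV.
\end{equation}

\noindent\textbf{Step 3 (Equilibrium revenue).} In an equilibrium of the auction of Lemma~\ref{lem:impl}, let $Y_i(v)$ be the probability of service at a best response of type $v>0$. The optimal payoff is convex in $v$, vanishes at $0$, and has subgradient $Y_i(v)$. Hence $Y_i(v)$ is unique outside a countable set, and $i$'s expected payment is $\mathcal R_i(Y_i)$. Because $0\le Y_i-Q^F_i\le\eps/n$ and $\E[\varphi_i(v_i)]=\underline v_i$,
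\[
\mathcal R_i(Y_i)-\mathcal R_i(Q^F_i)\ge-\frac\eps n\big(\E[\varphi_i(v_i)^-]+\underline v_i\big)
=-\frac\eps n\E[\varphi_i(v_i)^+]\ge-\frac\eps n\REV.
\]
The last inequality holds because singletons are feasible. Summing over $i$ and using \eqref{eq:rev} completes the proof. \hfill$\square$

\subsection{Proof of Proposition~\ref{prop:two}}\label{app:two}

Suppose that there is a sequence of monotone single-bid auctions whose guarantees tend to $1$. Take an equilibrium of each under the prior $F_1(v)=v^2$, $F_2(v)=\sqrt v$ on $[0,1]$. If $x_*$ is the probability that the higher value is served, the welfare loss is at least $\E[|v_1-v_2|(1-x_*)]$. Ties have probability zero, so $\E|x_i-\one\{v_i>v_j\}|\to0$ for $j\ne i$.

Let $X_i(b)$ be $i$'s interim probability of winning with bid $b$. Conditioning on $(v_i,b_i)$ gives $\E|X_i(b_i)-F_j(v_i)|\to0$. The function $U_i(v)=\sup_b(v-b)X_i(b)$ is convex, has $U_i(0)=0$, and satisfies $U_i'(v_i)=X_i(b_i)\in[0,1]$ almost surely. Because $F_i$ has a positive density, $U_i(v)\to\int_0^vF_j(t)\,dt$ uniformly on $[0,1]$. Whenever $X_i(b_i)>0$, we have $b_i=v_i-U_i(v_i)/X_i(b_i)$. Hence
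\[
b_1-\frac{v_1}3\to0\quad\text{and}\quad b_2-\frac{2v_2}3\to0\quad\text{in probability.}
\]

The event that $v_1\in(0.9,1)$ and $v_2\in(0.7,0.8)$ has positive probability. Thus every auction far enough along the sequence has bids $b_1<0.4<b_2$ with $x_1(b_1,b_2)>1/2$. By exchanging the two distributions, it also has bids $b_2'<0.4<b_1'$ with $x_2(b_1',b_2')>1/2$. Monotonicity gives
\[
x_1(b_1',b_2)+x_2(b_1',b_2)\ge x_1(b_1,b_2)+x_2(b_1',b_2')>1,
\]
which is infeasible. \hfill$\square$

\subsection{Proof of Proposition~\ref{prop:known}}\label{app:known}

Let $(v_1,v_2)$ equal $(1,\frac12)$, $(3,4)$, $(5,\frac12)$, and $(5,4)$ with probabilities $\frac13$, $\frac13$, $\frac3{10}$, and $\frac1{30}$. All other bidders have value $\frac12$. Suppose that $W/\OPT\to1$ along a sequence of auctions and equilibria. Then, in each state, the highest value is served with probability tending to $1$. Consider the three types of bidder 1.

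Type $1$ earns a nonnegative payoff, so some message with price at most $1$ wins against $v_2=\frac12$ with probability tending to $1$. Type $5$ can send that message, so her equilibrium payoff is at least $\frac9{10}\cdot4-o(1)$.

The payoff of type $3$ tends to zero. Hence messages with price at most $2$ win against $v_2=4$ with probability tending to zero, uniformly over such messages. Type $5$ wins against $v_2=4$ with probability tending to $1$, so eventually she has a best response with price above $2$. Her equilibrium payoff is then at most $3$, a contradiction. \hfill$\square$

\end{document}
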